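\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Pp}{\mathcal P}
\newcommand{\id}{\mathrm{id}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Bass--Serre trees for free quantum groups \\
and projections with scalar expectation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the operator algebras of the free orthogonal, free unitary and quantum permutation
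groups are amalgamated free products. For $O_n^+$ the edge algebra is a free Grassmannian, the
universal algebra of a projection with scalar partial trace. We then prove that such projections
exist in every extremal subfactor: if $[M:N]^{-1}=t(1-t)$ with $t<1/2$, every number in $[t,1-t]$
is the expectation onto $N$ of a projection of $M$. This completes the computation of Popa's
invariant $\Lambda(M,N)$ for extremal subfactors of index greater than $4$.

MSC 2020: 46L67 (46L37 46L09 19K35)
\end{abstract}

\bigskip

Vergnioux introduced quantum Cayley trees \cite{Ver05} in order to extend to free quantum groups
the method of Julg and Valette \cite{JV}. These objects differ from trees in an essential way:
the reversal of edges is not involutive, and edges at infinity must be added to obtain a Fredholm
module. $K$-amenability was later proved by another route \cite{Voigt,VV}. Later results also set
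the orthogonal free quantum groups apart from free products, since their first $L^2$-Betti number
vanishes \cite{Ver12} and their factors are strongly $1$-bounded \cite{BV}. Bass--Serre trees
have been used for quantum groups that are assembled from smaller ones, such as amalgamated free
products \cite{Ver04} and free wreath products \cite{FT}.

Our first result is that the free quantum groups themselves split. Cut the fundamental matrix
into two groups of columns, $u=(x_1,x_2)$. Let $\Aa_r$ be the algebra generated by $x_r$, and,
in the orthogonal case, let $\Dd$ be the one generated by the projection $x_1x_1^*$. Then the full
$C^*$-algebra, the reduced $C^*$-algebra and the von Neumann algebra of $O_F^+$ are the free
products of the completions of $\Aa_1$ and $\Aa_2$, amalgamated over that of $\Dd$. The same holds
for $U_F^+$ and $S_n^+$ (Theorem~\ref{thm:split}). The stabilizers are coideals instead of quantum
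subgroups. The associated tree has no edges at infinity, and its Julg--Valette operator has
commutators of finite rank.

For $O_n^+$, the edge algebra is universal for one relation: a projection of $M_n(\Dd)$ has scalar
partial trace. This relation makes sense in any subfactor $N\subset M$, and Popa \cite{Pop89}
introduced the set
\[
\Lambda(M,N)=\{\alpha\in[0,1] \mid E_N(f)=\alpha1 \text{ for some projection } f\in M\}.
\]
When $[M:N]^{-1}=t(1-t)$ with $t<1/2$, he computed this set outside of $[t,1-t]$, where it is
countable. As far as we know, the middle interval has remained undetermined in general. Our second
result is that $\Lambda(M,N)$ contains all of it as soon as $N\subset M$ is extremal
(Theorem~\ref{thm:scalar} and Corollary~\ref{cor:popa}). No assumption is made on the factors, on
the standard invariant or on the size of the index. It follows that the edge algebra of $O_n^+$
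embeds in every minimal action of $O_n^+$ on a II$_1$ factor, for all $n\geq3$.

We do not settle the main open question on these algebras, whether $L^\infty(U_n^+)$ is a free
group factor for $n\geq3$. Nor do we obtain a new proof of $K$-amenability, which would require
more information on the stabilizers.

\bigskip

\noindent The paper is organized as follows:
\begin{enumerate}\setlength{\itemsep}{-.5ex}
\item Section~\ref{sec:not} fixes the notation and states the results we use about subfactors.
\item Section~\ref{sec:coid} contains two technical facts about coideals.
\item Section~\ref{sec:split} proves the splitting theorem.
\item Section~\ref{sec:pres} presents the vertex and edge algebras by generators and relations.
\item Section~\ref{sec:scalar} constructs projections with scalar expectation. It can be read
directly after Section~\ref{sec:not}.
\item Section~\ref{sec:appl} gives applications to subfactors and to $KK$-theory.
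\end{enumerate}

\section{Notation}\label{sec:not}

We refer to \cite{Wor} for compact quantum groups. Fix $n\geq2$. The letter $G$ denotes one of the
quantum groups of \cite{VDW,Ban96,Wang}. Its Hopf $*$-algebra $\Ss$ is the universal unital
$*$-algebra generated by the entries of an $n\times n$ matrix $u$ subject to the following
relations, where $\bar u=(u_{ij}^*)$.
\begin{itemize}
\item[(O)] $G=O_F^+$, with $F\bar F=\pm1$: the matrix $u$ is unitary and $uF=F\bar u$.
\item[(U)] $G=U_F^+$: the matrices $u$ and $u'=F\bar uF^{-1}$ are unitary. Without loss of
generality $F$ is diagonal.
\item[(P)] $G=S_n^+$: each row and each column of $u$ consists of pairwise orthogonal projections
with sum $1$.
\end{itemize}
When $F=1$ we write $O_n^+$ and $U_n^+$. The coproduct is $\Delta(u_{ij})=\sum_k u_{ik}\otimes
u_{kj}$, the counit is $\epsilon$, and $h$ is the Haar state, which is faithful on $\Ss$. The full,
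reduced and von Neumann completions of $\Ss$ are $S$, $S_\red$ and $L^\infty(G)$. For a
$*$-subalgebra $\Bb\subset\Ss$ we write $C^*(\Bb)$ for its enveloping $C^*$-algebra, and
$\Bb_\red$, $\Bb''$ for its closures in $S_\red$ and $L^\infty(G)$.

The modular group of $h$ is given by $\sigma_s(u)=Q^{is}uQ^{is}$ for a positive matrix $Q$. In
case (P) we have $Q=1$. Otherwise $Q$ is obtained from $F^*F$ by transposition and functional
calculus, so it is block diagonal when $F$ is.

\bigskip

Now let $N\subset M$ be II$_1$ factors with finite index $\lambda^{-1}$. We denote by $\tau$ the
trace, by $E_N$ the trace preserving expectation, by $e_N\in B(L^2M)$ the Jones projection and by
$J$ the canonical conjugation. The inclusion is \emph{extremal} if the normalized traces of $M$
and $N'$ agree on $N'\cap M$. Irreducible inclusions are extremal. We use extremality only through
the following result of Popa \cite[Section~1]{Pop99}:
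\begin{equation}\label{eq:popa}
\text{if $N\subset M$ is extremal, then $C^*(M,e_N,JMJ)$ has a tracial state $\Tr$.}
\end{equation}

We also need the Davis--Kahan inequality \cite[Theorem~VII.3.1]{Bha}. If $a,c$ are self-adjoint,
$s\in\mathbb R$ and $\eta>0$, then
\begin{equation}\label{eq:DK}
\|1_{(-\infty,s]}(a)\,1_{[s+\eta,\infty)}(c)\|\leq\|a-c\|/\eta .
\end{equation}

\section{Complements on coideals}\label{sec:coid}

The arguments of this section are familiar in the theory of ergodic actions, see \cite{DCY}. We
include them in the form needed below.

Let $V$ be a finite-dimensional left $\Ss$-comodule. Given a basis $(e_i)$ of $V$, write the
coaction as $e_i\mapsto\sum_k w_{ik}\otimes e_k$. The basis can be chosen so that $w$ is unitary.
If $V$ lies in a comodule $*$-algebra, then for such a basis
\begin{equation}\label{eq:inv}
\textstyle\sum_i e_i^*e_i \text{ is invariant under the coaction.}
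\end{equation}
The invariant elements of $\Ss$ are the scalars. By (\ref{eq:inv}), every $*$-representation of a
coideal $*$-subalgebra of $\Ss$ on a pre-Hilbert space is therefore bounded.

\begin{df}
A unital $*$-subalgebra $\Bb\subset\Ss$ is an \emph{admissible coideal} if
$\Delta(\Bb)\subset\Ss\otimes\Bb$ and $\sigma_s(\Bb)=\Bb$ for all $s\in\mathbb R$. We then denote by
$E_\Bb:L^\infty(G)\to\Bb''$ the $h$-preserving conditional expectation given by Takesaki's theorem.
\end{df}

\begin{lem}\label{lem:exp}
Let $\Bb$ be an admissible coideal.
\begin{enumerate}
\item We have $E_\Bb(\Ss)=\Bb$, and $\Delta\circ E_\Bb=(\id\otimes E_\Bb)\circ\Delta$ on $\Ss$.
\item For $a_1,\dots,a_m\in\Ss$, the matrix $(E_\Bb(a_i^*a_j))$ is of the form $T^*T$, where $T$
is a rectangular matrix with entries in $\Bb$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The map $E_\Bb$ is the orthogonal projection onto $\Bb$ for the scalar product $h(a^*b)$. The
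isotypic components of $\Ss$ are finite-dimensional and pairwise orthogonal, and $\Bb$ is the sum
of its intersections with them. Hence $E_\Bb(\Ss)=\Bb$.

Let $(e_i)$ be an orthonormal basis of a finite-dimensional subcomodule of $\Ss$. The invariance
of $h$ gives $\sum_k w_{ik}^*w_{jk}=\delta_{ij}$, so that $\bar w$ is a unitary corepresentation.
It follows that the orthogonal complement of a subcomodule is a subcomodule, and $E_\Bb$ is
equivariant.

2. The $a_i$ lie in a finite-dimensional subcomodule, so it suffices to treat an orthonormal basis
$e_1,\dots,e_m$ as above. By the first point, $X=(E_\Bb(e_i^*e_j))$ belongs to the unital
$*$-algebra
\[
\mathcal R=\{T\in M_m(\Bb)\mid(\id\otimes\Delta)(T)=\bar w_{12}T_{13}\bar w_{12}^*\}.
\]
Applying $\epsilon$ to the last leg, we see that the entries of any $T\in\mathcal R$ are linear
combinations of the elements $w_{ik}^*w_{jl}$. Thus $\mathcal R$ is a finite-dimensional
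$C^*$-subalgebra of $M_m(L^\infty(G))$. Since $E_\Bb$ is completely positive, $X$ is positive, and
its square root lies in $\mathcal R$.
\end{proof}

\begin{prp}\label{prp:ind}
Let $\Bb\subset\Cc$ be admissible coideals. Every representation of $\Bb$ on a Hilbert space is a
subrepresentation of the restriction of a representation of $\Cc$. Hence $C^*(\Bb)$ embeds in
$C^*(\Cc)$, and $E_\Bb$ extends to a conditional expectation $C^*(\Cc)\to C^*(\Bb)$.
\end{prp}

\begin{proof}
Let $\pi$ be a representation of $\Bb$ on $H$. By Lemma~\ref{lem:exp}, the form
\[
(a\otimes\xi\mid a'\otimes\xi')=(\xi\mid\pi(E_\Bb(a^*a'))\xi')
\]
is positive on $\Cc\otimes H$. Left multiplication defines a representation $\tilde\pi$ of $\Cc$
on the separated completion. The map $V:\xi\mapsto1\otimes\xi$ is isometric. For $b\in\Bb$ the
vector $b\otimes\xi-1\otimes\pi(b)\xi$ is null, so that $\tilde\pi(b)V=V\pi(b)$. Moreover
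$V^*\tilde\pi(a)V=\pi(E_\Bb(a))$ for $a\in\Cc$. Taking $\pi$ faithful on $C^*(\Bb)$ gives the
last two assertions.
\end{proof}

\section{Splitting of free quantum groups}\label{sec:split}

Fix a partition of $\{1,\dots,n\}$ into two non-empty sets $I_1$, $I_2$. In case (O) we require
that $F=F_1\oplus F_2$ be block diagonal for this partition. Every $O_F^+$ with $n\geq3$ admits
such a partition, because up to isomorphism $F$ is a direct sum of blocks of size $1$ or $2$
\cite[Section~5]{BdRV}.

\begin{df}\label{df:alg}
For $r=1,2$, let $x_r$ be the matrix formed by the columns of $u$ indexed by $I_r$, and put
$p=x_1x_1^*=1-x_2x_2^*$. In case (U), define $x_r'$ and $p'$ from $u'$ in the same way.
\begin{enumerate}
\item The \emph{vertex algebra} $\Aa_r$ is the unital $*$-algebra generated by the entries of $x_r$.
\item The \emph{edge algebra} $\Dd\subset\Aa_1\cap\Aa_2$ is the unital $*$-algebra generated by the
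entries of $p$, together with those of $p'$ in case (U).
\end{enumerate}
\end{df}

We have $(\id\otimes\Delta)(x_r)=u_{12}(x_r)_{13}$ and
$(\id\otimes\Delta)(p)=u_{12}p_{13}u_{12}^*$. Since $Q=Q_1\oplus Q_2$, we also have
$\sigma_s(x_r)=Q^{is}x_rQ_r^{is}$ and $\sigma_s(p)=Q^{is}pQ^{-is}$. Similar formulas hold for $p'$.
Therefore $\Aa_1$, $\Aa_2$ and $\Dd$ are admissible coideals.

\begin{lem}\label{lem:alg}
The canonical map from the algebraic amalgamated free product $\Aa_1*_\Dd\Aa_2$ to $\Ss$ is an
isomorphism.
\end{lem}

\begin{proof}
Consider the matrix $v=(x_1,x_2)$ with entries in $\Aa_1*_\Dd\Aa_2$. We check that it satisfies
the defining relations of $\Ss$. In $\Aa_1$ we have $x_1^*x_1=1$ and $x_1x_1^*=p$. In $\Aa_2$ we
have $x_2^*x_2=1$ and $x_2x_2^*=1-p$. The two copies of $p$ are identified, so
\[
vv^*=1 \quad\text{and}\quad x_1^*x_2=x_1^*p(1-p)x_2=0 .
\]
Thus $v$ is unitary. In case (O), the relation $vF=F\bar v$ consists of the relations
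$x_rF_r=F\bar x_r$, which hold in $\Aa_r$. In case (U), the same computation with $p'$ shows that
$F\bar vF^{-1}$ is unitary.

In case (P), each column relation holds in one of the $\Aa_r$. The matrix $p$ is diagonal, with
$p_{ii}=\sum_{j\in I_1}v_{ij}$ and $1-p_{ii}=\sum_{j\in I_2}v_{ij}$. So the rows of $v$ sum to $1$,
and $v_{ij}v_{il}=v_{ij}p_{ii}(1-p_{ii})v_{il}=0$ for $j\in I_1$, $l\in I_2$. The remaining row
relations hold in the $\Aa_r$.

We obtain a $*$-homomorphism $\Ss\to\Aa_1*_\Dd\Aa_2$ sending $u$ to $v$. It is inverse to the
canonical map, as one sees on the generators.
\end{proof}

Put $\Aa_r^\circ=\Aa_r\cap\ker E_\Dd$. A \emph{reduced word} is a non-empty product of elements
taken alternately from $\Aa_1^\circ$ and $\Aa_2^\circ$.

\begin{thm}\label{thm:split}
Let $G$ be $O_F^+$, $U_F^+$ or $S_n^+$, and use the notation of Definition~\ref{df:alg}. Then
$E_\Dd$ vanishes on all reduced words, and
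\begin{align*}
S&=C^*(\Aa_1)*_{C^*(\Dd)}C^*(\Aa_2) &&\text{(full amalgamated free product)},\\
S_\red&=\Aa_{1,\red}*_{\Dd_\red}\Aa_{2,\red} &&\text{(reduced amalgamated free product)},\\
L^\infty(G)&=\Aa_1''*_{\Dd''}\Aa_2'' .
\end{align*}
The last two products are taken with respect to $E_\Dd$. The inclusion $\Dd''\subset\Aa_r''$ is
strict, provided in case \textup{(P)} that $|I_r|\geq2$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:exp}, $\Aa_r=\Dd\oplus\Aa_r^\circ$ both as a $\Dd$-bimodule and as a comodule.
When $\Dd$ is a bimodule direct summand of both factors, the algebraic amalgamated free product is
the direct sum of $\Dd$ and of the alternating tensor products
$\Aa_{r_1}^\circ\otimes_\Dd\cdots\otimes_\Dd\Aa_{r_m}^\circ$, see \cite[Section~5]{Voic}. By
Lemma~\ref{lem:alg} we thus have
\[
\Ss=\Dd\oplus\Ww ,
\]
where $\Ww$ is the span of the reduced words.

Since $\Delta$ is multiplicative and $\Delta(\Aa_r^\circ)\subset\Ss\otimes\Aa_r^\circ$, we have
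$\Delta(\Ww)\subset\Ss\otimes\Ww$. For $w\in\Ww$, the invariance of the Haar state then gives
\[
h(w)1=(h\otimes\id)\Delta(w)\in\Ww\cap\Dd=\{0\}.
\]
Because $\Dd\Ww\subset\Ww$, it follows that $h(dw)=0$ for all $d\in\Dd$, that is, $E_\Dd(w)=0$.

The algebras $\Aa_1$ and $\Aa_2$ are therefore free with amalgamation for the faithful expectation
$E_\Dd$, and so are their closures. They generate $\Ss$, which proves the second and third
identities. The first one follows from Lemma~\ref{lem:alg} and the universal properties. The maps
$C^*(\Dd)\to C^*(\Aa_r)$ are injective by Proposition~\ref{prp:ind}.

Finally, let $g$ be the diagonal matrix equal to $-1$ on $I_r$ and to $1$ elsewhere. In case (P),
take instead the matrix of a transposition of $I_r$. Then $u\mapsto ug$ defines an $h$-preserving
automorphism of $\Ss$ which fixes $\Dd$ pointwise and does not fix $x_r$. Hence
$\Dd''\neq\Aa_r''$.
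\end{proof}

\section{Vertex and edge algebras}\label{sec:pres}

In this section $F=1$ and $I_1=\{1,\dots,k\}$, with $1\leq k<n$. Vertex algebras are then the
noncommutative spheres of Banica and Goswami \cite{BG} when $k=1$, and the row algebras of Banica,
Skalski and So\l tan \cite{BSS} in general. In \cite{BSS} these algebras are shown, by an
ergodicity argument, to have the same reduced version as certain universal algebras. Combining
that argument with Proposition~\ref{prp:ind}, we obtain the statement for the full
$C^*$-algebras.

Let $\Uu$ be the universal unital $*$-algebra given by one of the following presentations, in
which $x$ is an $n\times k$ matrix and $p$ an $n\times n$ matrix.
\begin{itemize}
\item[(a)] For $O_n^+$: $x=\bar x$ and $x^*x=1$.
\item[(b)] For $U_n^+$: $x^*x=1$ and $\bar x^*\bar x=1$.
\item[(c)] For $S_n^+$: each row and each column of $x$ consists of pairwise orthogonal
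projections, and each column has sum $1$.
\item[(d)] For $O_n^+$: $p=p^*=p^2$ and $\sum_ip_{ii}=k$. We call this algebra a \emph{free
Grassmannian}.
\item[(e)] For $S_n^+$: $p$ is a diagonal projection and $\sum_ip_{ii}=k$.
\end{itemize}
There is an obvious surjection $\phi:\Uu\to\Bb$, where $\Bb=\Aa_1$ in cases (a)--(c) and $\Bb=\Dd$
in cases (d) and (e).

\begin{thm}\label{thm:pres}
Every representation of $\Uu$ on a Hilbert space factors through $\phi$. Consequently
$C^*(\Uu)=C^*(\Bb)$ is a $C^*$-subalgebra of $S$, and is the range of a conditional expectation.
\end{thm}

\begin{proof}
The matrices $u_{12}x_{13}$ and $u_{12}p_{13}u_{12}^*$ satisfy the relations imposed on $x$ and
$p$. So they define a coaction $\beta:\Uu\to\Ss\otimes\Uu$, for which $\phi$ is equivariant. We
first show that the invariant elements of $\Uu$ are scalars.

The invariant elements form the image of $(h\otimes\id)\beta$. Apply this map to a monomial in the
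generators. By the Weingarten formula \cite{BC1,BC2}, the result is a linear combination of sums
of monomials, in which the summation indices are identified along a non-crossing partition. These
indices are the row indices of the letters $x$, and both indices of the letters $p$ in case (d).
In case (e) we use one index for each letter $p_{ii}$. The partition is a pairing for $O_n^+$, and
a pairing of letters with adjoint letters for $U_n^+$.

A non-crossing partition has a block which is an interval. Summing over the index of this block
produces one of the following expressions:
\begin{itemize}
\item in cases (a) and (b), $\sum_ix_{ij}^*x_{il}=\delta_{jl}$ or $\sum_ix_{ij}x_{il}^*=\delta_{jl}$;
\item in case (c), $\sum_ix_{ij_1}\cdots x_{ij_m}$, which is $1$ if $j_1=\dots=j_m$ and $0$
otherwise;
\item in case (d), $\sum_ip_{ii}=k$ or $\sum_ip_{ji}p_{il}=p_{jl}$;
\item in case (e), $\sum_ip_{ii}^m=k$.
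\end{itemize}
Each time we are left with a multiple of a shorter sum of the same kind. By induction all these
sums are scalars.

Now $\ker\phi$ is an ideal and a subcomodule which does not contain $1$. So it contains no
non-zero invariant element. By (\ref{eq:inv}), every finite-dimensional subcomodule of $\ker\phi$
has a basis such that $\sum_ie_i^*e_i=0$, and is therefore killed by every Hilbert space
representation. This proves the first assertion. The second one follows from
Proposition~\ref{prp:ind} with $\Cc=\Ss$.
\end{proof}

Proposition~\ref{prp:ind} also turns the theorem into a completion result. In case (c) it is a
quantum form of the completion of Latin rectangles to Latin squares.

\begin{cor}
Let $x$ or $p$ be a matrix of operators on a Hilbert space $H$ satisfying one of the presentations
\textup{(a)--(e)}. There is a representation of $\Ss$ on a Hilbert space containing $H$ in which
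the entries of $x_1$, respectively of $x_1x_1^*$, reduce $H$ and restrict to the given operators.
\end{cor}

\section{Projections with scalar expectation}\label{sec:scalar}

In this section $N\subset M$ is an extremal inclusion of II$_1$ factors of index $\lambda^{-1}$,
and $\alpha\in(0,1)$ satisfies
\begin{equation}\label{eq:alpha}
\alpha(1-\alpha)>\lambda .
\end{equation}
Let $\Pp$ be the set of projections of $M$ of trace $\alpha$. It is complete for $\|\cdot\|_2$. We
want to show that the function
\[
\Phi(f)=\tfrac12\|E_N(f)-\alpha\|_2^2
\]
vanishes at some point of $\Pp$.

The finite-dimensional model for this problem is the Morse theory of the squared norm of a moment
map \cite{Kir}, applied to quiver representations \cite{King}. There, a critical point which is
not a zero splits as a direct sum, and a dimension count provides a direction of descent. We
replace dimensions by the trace (\ref{eq:popa}), and compactness by a variational principle. The
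closest earlier results concern sums of projections equal to a scalar: see \cite{KRS}, and Ozawa's
appendix to \cite{MR} for their realization in the hyperfinite factor.

We start with the dimension count.

\begin{lem}\label{lem:dim}
Let $q_1,q_2\in M$ and $p_1,p_2\in N$ be projections. Assume that for some $\gamma>0$ we have
$\|E_N(p_1xp_2)\|_2\geq\gamma\|x\|_2$ for all $x\in q_1Mq_2$. Then
\[
\tau(q_1)\tau(q_2)\leq\lambda\,\tau(p_1)\tau(p_2).
\]
\end{lem}

\begin{proof}
The operators $q=q_1Jq_2J$ and $e=e_Np_1Jp_2J$ are projections of $C^*(M,e_N,JMJ)$, and the
hypothesis reads $qeq\geq\gamma^2q$. So $eq(qeq)^{-1/2}$ is a partial isometry of this
$C^*$-algebra, with initial projection $q$ and range contained in that of $e$. Hence
$\Tr(q)\leq\Tr(e)$.

A positive tracial functional on a II$_1$ factor is a multiple of the trace. Applying this to
$x\mapsto\Tr(xJq_2J)$ on $M$, and then to $\Tr$ on $JMJ$, we get $\Tr(q)=\tau(q_1)\tau(q_2)$.
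Since $e_N$ commutes with $N$ and $JNJ$, we get in the same way
$\Tr(e)=\tau(p_1)\tau(p_2)\Tr(e_N)$. Finally the basic construction is the linear span of $Me_NM$,
so it is contained in $C^*(M,e_N,JMJ)$. It is a II$_1$ factor in which $e_N$ has trace $\lambda$,
whence $\Tr(e_N)=\lambda$.
\end{proof}

The next lemma is a case of the principle of Borwein and Preiss \cite{BP}. It is important for us
that the perturbation is small in the operator norm.

\begin{lem}\label{lem:BP}
Let $f_0\in\Pp$ and $\rho>0$. There exist $f\in\Pp$ and a self-adjoint $b\in M$ with
$\|b\|\leq\rho$, such that $f$ minimizes $\Phi+\tau(b\,\cdot\,)$ on $\Pp$ and
$\rho\|f-f_0\|_2^2\leq2\Phi(f_0)$.
\end{lem}

\begin{proof}
Put $\Phi_0=\Phi$. Inductively, put $\Phi_{i+1}=\Phi_i+2^{-i-1}\rho\|\cdot-f_i\|_2^2$ and choose
$f_{i+1}\in\Pp$ such that
\[
\Phi_{i+1}(f_{i+1})\leq\min\big(\Phi_{i+1}(f_i),\ \inf\Phi_{i+1}+8^{-i-1}\big).
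\]
Since $\Phi_{i+1}(f_i)=\Phi_i(f_i)$, the sequence $\Phi_i(f_i)$ is non-increasing. For $i\geq1$,
\[
2^{-i-1}\rho\|f_{i+1}-f_i\|_2^2=\Phi_{i+1}(f_{i+1})-\Phi_i(f_{i+1})
\leq\Phi_i(f_i)-\inf\Phi_i\leq8^{-i}.
\]
So $(f_i)$ converges to some $f\in\Pp$. The functions $\Phi_i$ converge uniformly to a continuous
function $\Phi_\infty$, and
\[
\Phi_\infty(f)=\lim\Phi_i(f_i)=\inf\Phi_\infty\leq\Phi(f_0).
\]
As $\Phi_\infty(f)\geq\frac\rho2\|f-f_0\|_2^2$, this gives the required inequality. For $g\in\Pp$
we have $\|g-f_i\|_2^2=2\alpha-2\tau(gf_i)$. Hence $\Phi_\infty$ differs by a constant from
$\Phi+\tau(b\,\cdot\,)$, where $b=\rho\,(1-2\sum_{i\geq0}2^{-i-1}f_i)$ has norm at most $\rho$.
\end{proof}

\begin{prp}\label{prp:min}
There exists $\rho_0>0$, depending only on $\alpha$ and $\lambda$, with the following property. If
$0<\rho\leq\rho_0$, if $b\in M$ is self-adjoint with $\|b\|\leq\rho$, and if $f$ minimizes
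$\Phi+\tau(b\,\cdot\,)$ on $\Pp$, then $\|E_N(f)-\alpha\|_2\leq\rho^{3/5}$.
\end{prp}

\begin{proof}
Put $a=E_N(f)-\alpha\in N$ and $c=a+b$. By (\ref{eq:alpha}) we can fix $\kappa>0$ such that
$2\kappa<\min(\alpha,1-\alpha)$ and
\begin{equation}\label{eq:kappa}
(\alpha-2\kappa)(1-\alpha-2\kappa)\geq(1+\kappa)^2\lambda .
\end{equation}
Put $\eta=(4\rho)^{2/3}$ and $\theta=\rho/\eta=\sqrt\eta/4$. Let $m$ be the least integer such that
$(1+\kappa)^m\geq2/\eta$, so that $m=O(\log(1/\eta))$. We take $\rho_0$ small enough to ensure that
$\eta<1$, $\theta^2\leq\kappa$ and $2m\eta\leq\kappa$.

\medskip

1. \emph{Variations.} For $x\in fM(1-f)$, put $z=x^*-x$ and consider the path
$s\mapsto e^{sz}fe^{-sz}$ in $\Pp$. Its first two derivatives at $0$ are $x+x^*$ and
$2(x^*x-xx^*)$. The first order condition at the minimum is $\tau(c(x+x^*))=0$ for all such $x$,
which means that $c$ commutes with $f$. The second order condition is
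\[
\|E_N(x+x^*)\|_2^2+2\tau(c(x^*x-xx^*))\geq0 .
\]
It implies that
\begin{equation}\label{eq:hess}
\tau(cxx^*)-\tau(cx^*x)\leq2\|E_N(x)\|_2^2\qquad(x\in fM(1-f)).
\end{equation}

\medskip

2. \emph{An inequality for the distribution of $a$.} Write
\[
L(y)=\tau(1_{(-\infty,y]}(a)),\qquad U(y)=\tau(1_{[y,\infty)}(a)).
\]
Let $0\leq s'\leq\kappa$ and $s\geq s'+\eta$. Consider the projections
\begin{align*}
q_1&=f\,1_{[s,\infty)}(c), & q_2&=(1-f)\,1_{(-\infty,s']}(c),\\
p_1&=1_{(s-\eta,\infty)}(a), & p_2&=1_{(-\infty,s'+\eta)}(a).
\end{align*}
For $x\in q_1Mq_2$, the left-hand side of (\ref{eq:hess}) is at least $\eta\|x\|_2^2$. By
(\ref{eq:DK}) we have $\|(1-p_i)q_i\|\leq\theta$, hence $\|x-p_1xp_2\|_2\leq2\theta\|x\|_2$.
Therefore
\[
\|E_N(p_1xp_2)\|_2\geq\big(\sqrt{\eta/2}-\sqrt\eta/2\big)\|x\|_2 ,
\]
and the constant is positive. Lemma~\ref{lem:dim} yields
\begin{equation}\label{eq:upper}
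\tau(q_1)\tau(q_2)\leq\lambda\,U(s-\eta)L(s'+\eta).
\end{equation}

We next bound $\tau(q_1)$ and $\tau(q_2)$ from below. Let $r=1_{[s+\eta,\infty)}(a)\in N$. We have
$\tau(fr)=\tau((\alpha+a)r)\geq\alpha\tau(r)$, and $\|1_{(-\infty,s)}(c)\,r\|\leq\theta$ by
(\ref{eq:DK}). Since $f-q_1\leq1_{(-\infty,s)}(c)$, we get
\[
\tau(q_1)\geq\tau(fr)-\tau(r(f-q_1)r)\geq(\alpha-\theta^2)\,U(s+\eta).
\]
The same argument with $1-f$ and the projection $1_{(-\infty,s'-\eta]}(a)$ gives
\[
\tau(q_2)\geq(1-\alpha-s'-\theta^2)\,L(s'-\eta).
\]
Together with (\ref{eq:kappa}) and (\ref{eq:upper}), these estimates show that
\begin{equation}\label{eq:dist}
(1+\kappa)^2\,U(s+\eta)L(s'-\eta)\leq U(s-\eta)L(s'+\eta).
\end{equation}

\medskip

3. \emph{Decay of the tails.} Since $\tau(a)=0$ and $a\geq-1$, we have
$0\geq-L(\eta)+\eta(1-L(\eta))$, so that $L(\eta)>\eta/2$. By the choice of $m$, the inequalities
$L((2j+1)\eta)>(1+\kappa)L((2j-1)\eta)$ cannot hold for all $j=1,\dots,m$. So there is a number
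$s'=2j\eta\leq2m\eta\leq\kappa$ such that
\[
0<L(s'+\eta)\leq(1+\kappa)L(s'-\eta).
\]
For this $s'$, (\ref{eq:dist}) gives $U(s+\eta)\leq(1+\kappa)^{-1}U(s-\eta)$ whenever
$s\geq s'+\eta$. Hence $U(s'+2l\eta)\leq(1+\kappa)^{-l}$ for every integer $l\geq0$. The positive
part of $a$ therefore satisfies
\[
\|a_+\|_2\leq s'+2\eta\Big(\sum_{l\geq0}(l+1)^2(1+\kappa)^{-l}\Big)^{1/2}
=O\big(\eta\log(1/\eta)\big).
\]

Replacing $(f,\alpha,b)$ by $(1-f,1-\alpha,-b)$ preserves the hypotheses and (\ref{eq:kappa}), and
changes $a$ into $-a$. So the same bound holds for the negative part. Thus
$\|a\|_2=O(\rho^{2/3}\log(1/\rho))$, with a constant depending only on $\kappa$. This is at most
$\rho^{3/5}$ if $\rho_0$ is small enough.
\end{proof}

\begin{thm}\label{thm:scalar}
Let $N\subset M$ be an extremal inclusion of II$_1$ factors of finite index, and let
$\alpha\in(0,1)$ satisfy $\alpha(1-\alpha)>[M:N]^{-1}$. Then there is a projection $f\in M$ such
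that $E_N(f)=\alpha1$.
\end{thm}

\begin{proof}
Put $\rho_j=2^{-j}\rho_0$ and choose any $g_{-1}\in\Pp$. For $j\geq0$, let $g_j$ be the projection
given by Lemma~\ref{lem:BP} applied to $g_{j-1}$ and $\rho_j$. By Proposition~\ref{prp:min} we have
$2\Phi(g_j)\leq\rho_j^{6/5}$, and therefore
\[
\|g_{j+1}-g_j\|_2^2\leq2\Phi(g_j)/\rho_{j+1}\leq2\rho_j^{1/5}.
\]
Hence $(g_j)$ converges to some $f\in\Pp$, and $\Phi(f)=0$.
\end{proof}

\begin{rem}
Extremality cannot be omitted. Let $e\in M$ be a projection of trace $t<1/2$, assume that there is
an isomorphism $\psi:eMe\to(1-e)M(1-e)$, and put $N=\{y+\psi(y)\mid y\in eMe\}$. The index is
$1/(t(1-t))$. For a projection $f\in M$, the equation $E_N(f)=\alpha$ reads
\[
t\,\psi(efe)+(1-t)w=\alpha(1-e),\qquad\text{where } w=(1-e)f(1-e).
\]
If $t<\alpha<1-t$, then $w-w^2=|ef(1-e)|^2$ is invertible in $(1-e)M(1-e)$. This forces
$\tau(1-e)\leq\tau(e)$, which is false.
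\end{rem}

\section{Applications}\label{sec:appl}

\subsection{Subfactors and minimal actions}

Let $[M:N]=\lambda^{-1}>4$ and write $\lambda=t(1-t)$ with $t<1/2$. Define $\alpha_0=0$ and
$\alpha_{j+1}=\lambda/(1-\alpha_j)$, a sequence which increases to $t$. The set $\Lambda(M,N)$ is
invariant under $\alpha\mapsto1-\alpha$, and Popa proved in \cite{Pop89} that
$\Lambda(M,N)\cap[0,t)=\{\alpha_j\mid j\geq0\}$. We can now describe the whole set.

\begin{cor}\label{cor:popa}
If $N\subset M$ is extremal of index greater than $4$, then
\[
\Lambda(M,N)=\{\alpha_j\mid j\geq0\}\cup[t,1-t]\cup\{1-\alpha_j\mid j\geq0\}.
\]
In particular this set depends only on the index.
\end{cor}

\begin{proof}
Theorem~\ref{thm:scalar} covers the open interval $(t,1-t)$. The endpoints come from the following
known construction. Let $e_0\in M$, $e_{-1}\in N$, \dots\ be the Jones projections of a tunnel. The
factors $R=\{e_j\mid j\leq0\}''$ and $R_\lambda=\{e_j\mid j\leq-1\}''$ satisfy $E_N(R)=R_\lambda$.
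By \cite[Section~5]{PP}, $R_\lambda'\cap R$ contains a projection $f$ of trace $t$. Then $E_N(f)$
is central in $R_\lambda$, hence equal to $t$.
\end{proof}

We return to $G=O_n^+$. A trace preserving action $\beta:M\to L^\infty(G)\,\bar\otimes\,M$ on a
II$_1$ factor is \emph{minimal} if it is faithful and its fixed point algebra $M^G$ has trivial
relative commutant. For such an action, put
\[
B=\{T\in M_n(M)\mid(\id\otimes\beta)(T)=u_{12}T_{13}u_{12}^*\}.
\]
By Banica's extension of Wassermann's construction \cite{Ban01}, $M^G\subset B$ is an irreducible
inclusion of II$_1$ factors of index $n^2$. Its expectation is $T\mapsto\frac1n\sum_iT_{ii}$.

\begin{cor}
Let $n\geq3$ and $1\leq k<n$, and let $\Dd$ be the edge algebra of $O_n^+$ for $|I_1|=k$. Then
$\Dd''$ admits an equivariant trace preserving embedding into every II$_1$ factor with a minimal
action of $O_n^+$. In particular $\Dd''$ embeds in $L(\FF_{n+2})$.
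\end{cor}

\begin{proof}
The number $\alpha=k/n$ satisfies $\alpha(1-\alpha)\geq(n-1)/n^2>1/n^2$. By
Theorem~\ref{thm:scalar} there is a projection $f\in B$ with $\sum_if_{ii}=k$. By
Theorem~\ref{thm:pres}, $p\mapsto f$ defines a $*$-homomorphism $\pi:\Dd\to M$, which is
equivariant by definition of $B$. The invariance of $\tau$ gives
$(\id\otimes\tau\pi)\Delta(d)=\tau\pi(d)1$ for $d\in\Dd$. Applying $h$ we obtain $\tau\pi=h$, so
$\pi$ extends to a normal embedding of $\Dd''$.

For the last assertion, let $s_1,\dots,s_{n+2}$ be a free semicircular family generating
$L(\FF_{n+2})$. Put $\beta(s_i)=\sum_ju_{ij}\otimes s_j$ for $i\leq n$, and $\beta(s_i)=1\otimes s_i$
for $i>n$. Moments are sums over non-crossing pairings, so $\beta$ preserves the trace and defines
an action, which is clearly faithful. It is minimal because the fixed point algebra contains the
free factor $W^*(s_{n+1},s_{n+2})$, whose relative commutant is trivial.
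\end{proof}

\subsection{$KK$-theory}

For a group acting on a tree, Julg and Valette \cite{JV} construct a Fredholm module on the
$\ell^2$-spaces of vertices and edges, and show that it is homotopic to the trivial
representation. The construction was adapted to amalgamated free products of quantum groups in
\cite{Ver04}. Theorem~\ref{thm:split} makes it available for all the quantum groups of
Section~\ref{sec:split}, and we follow the same argument.

Inducing the counit from $\Aa_1$, $\Aa_2$ and $\Dd$ as in Proposition~\ref{prp:ind}, we obtain
representations of $S$ on Hilbert spaces $K_1$, $K_2$ and $K_e$, with cyclic unit vectors $\xi_1$,
$\xi_2$ and $\xi_e$. The space of \emph{vertices} is $K_v=K_1\oplus K_2$, and the space of
\emph{edges} is $K_e$. We denote the representations by $\pi_v$ and $\pi_e$.

\begin{thm}
There is a co-isometry $T:K_v\to K_e$ with kernel $\CC\xi_1$ such that $T\pi_v(a)-\pi_e(a)T$ has
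finite rank for all $a\in\Ss$. The class of $(K_v,K_e,T)$ in $KK(S,\CC)$ is that of the counit.
\end{thm}

\begin{proof}
Let $\Ww_r$ be the span of the reduced words whose last letter is in $\Aa_r^\circ$, and write
$r'=3-r$. By Theorem~\ref{thm:split}, the spaces $\Dd$, $\Ww_1$, $\Ww_2$ are pairwise orthogonal
for $E_\Dd(a^*b)$. Hence $K_e=\CC\xi_e\oplus L_1\oplus L_2$, where $L_r$ is the closure of
$\Ww_r\xi_e$.

Let $w,w'\in\Dd+\Ww_{r'}$ and $a\in\Aa_r^\circ$. Then $w'a\in\Ww_r$, so that $h(w^*w'a)=0$. This
shows that $E_{\Aa_r}(w^*w')=E_\Dd(w^*w')$. Moreover $\Ss$ is spanned by $(\Dd+\Ww_{r'})\Aa_r$.
Therefore $w\xi_r\mapsto w\xi_e$, for $w\in\Dd+\Ww_{r'}$, defines a unitary
\[
T_r:K_r\to\CC\xi_e\oplus L_{r'},\qquad T_r\xi_r=\xi_e .
\]
The space $\Dd+\Ww_{r'}$ is stable under left multiplication by $\Aa_{r'}$, and $\Ww_{r'}$ is
stable under left multiplication by $\Aa_r$. So $T_r$ intertwines the actions of $\Aa_{r'}$, and
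its restriction to $K_r\ominus\CC\xi_r$ intertwines those of $\Aa_r$.

Define a unitary $V_r:K_v\to\CC\oplus K_e$ by $V_r\xi_r=1\in\CC$, by $V_r=T_r$ on
$K_r\ominus\CC\xi_r$, and by $V_r=T_{r'}$ on $K_{r'}$. It intertwines the restrictions of $\pi_v$
and $\epsilon\oplus\pi_e$ to $\Aa_r$. We have $V_2=V_1\Sigma$, where $\Sigma$ exchanges $\xi_1$ and
$\xi_2$ and is the identity on their orthogonal complement. Let $T$ be the component of $V_1$ in
$K_e$. Since $\Sigma-1$ has finite rank and $\Aa_1$, $\Aa_2$ generate $\Ss$, the first assertion
follows.

Choose a path of unitaries $(\Sigma_s)_{0\leq s\leq1}$ from $1$ to $\Sigma$, equal to the identity
on $\{\xi_1,\xi_2\}^\perp$. Each $\Sigma_s$ commutes with $\pi_v(\Dd)$, because $\Dd$ acts by
$\epsilon$ on $\xi_1$ and $\xi_2$. By Theorem~\ref{thm:split} there are representations $\pi_s$ of
$S$ equal to $\pi_v$ on $\Aa_1$ and to $\Sigma_s\pi_v(\cdot)\Sigma_s^*$ on $\Aa_2$. They depend
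continuously on $s$ and agree with $\pi_v$ modulo compact operators, so they define a homotopy of
Fredholm modules. At $s=1$ we have $V_1\pi_1(\cdot)V_1^*=\epsilon\oplus\pi_e$. The module is then
the sum of the counit and of a degenerate module.
\end{proof}

\end{document}
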